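# Convergence of embedding calculus via the complement

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in target dimension at least five, the Goodwillie–Weiss tower converges at every embedding whose complement has the tangential 2-type of the target. There is no hypothesis on the codimension or on the boundary of the source. In codimension two we identify the limit of the tower, including its set of components, over every homotopy class with framed algebraic dual spheres. We also prove two converses, which show that the condition on the fundamental group cannot be dropped.

## 1. Introduction

Throughout, $N$ is a connected smooth manifold of dimension $d\ge5$. Write $\pi=\pi_1N$, let $p:\tilde N\to N$ be the universal cover, and let $w_2:\pi_2N\to\mathbb Z/2$ be evaluation of the second Stiefel–Whitney class.

Let $(M;\partial_0M,\partial_1M)$ be a nonempty compact smooth manifold triad of dimension at most $d$, with a fixed embedding $\partial_0M\subset\partial N$. Either part of $\partial M$ may be empty. Let $q$ be the handle dimension of $M$ relative to $\partial_0M$. All maps are relative to $\partial_0M$, and embeddings meet $\partial N$ only there. Embedding calculus [W] provides maps
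$$\eta_k:\operatorname{Emb}(M,N)\to T_k(M,N),\qquad \eta:\operatorname{Emb}(M,N)\to T_\infty(M,N)=\operatorname{holim}_kT_k(M,N).$$

### Previous results

The main theorem of Goodwillie–Weiss [GW, 2.5, 5.1], which rests on Goodwillie–Klein [GK], is the following.

**(GKW)** *If $q\le d-3$, then $\eta_k$ is $(k(d-q-2)-q+1)$-connected, and $\eta$ is an equivalence.*

The strongest improvement I know is due to Krannich and Kupers [KK3, §6].

**(KK)** *Let $\dim M=d\ge5$. Suppose that $\partial_1M\to M$ is an equivalence on tangential 2-types. That is, it is an equivalence on fundamental groupoids, and at each basepoint $w_2$ vanishes on $\pi_2M$ if and only if it vanishes on $\pi_2\partial_1M$. Then $\eta$ is an equivalence.*

They treat positive codimension by passing to normal disc bundles. For a closed connected $M$ of codimension two, their hypothesis forces the normal circle bundle to have the same fundamental group as $M$. It therefore fails whenever the normal bundle is trivial or $\pi_2M=0$.

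Convergence is also known for targets of dimension at most two [KK1] and in some examples in [KnK]. Examples of divergence appear in [KK2] and [GRW].

### New results

We replace the hypotheses on the source by a hypothesis on the complement $C=N\setminus e(M)$ of an embedding $e$.

- Call $e$ **negligible** if $C$ is nonempty and connected and $\pi_1C\to\pi_1N$ is an isomorphism.
- Call $e$ **admissible** if, in addition, $w_2(\pi_2C)=w_2(\pi_2N)$.

The two notions agree when $\tilde N$ is spin. Admissible embeddings form a union of components $\operatorname{Emb}^{\rm ad}(M,N)$. Under the hypotheses of (GKW) or (KK), every embedding is admissible.

**Theorem A.** *For every $M$, the map $\eta:\operatorname{Emb}^{\rm ad}(M,N)\to T_\infty(M,N)$ is an equivalence onto a union of path components.*

Let $\Lambda$ be the local system $\mathbb Z\pi$ on $N$, twisted by orientations. A map $f:M\to N$ has umkehr homomorphisms
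$$f^!:H_i(\tilde N)\cong H_c^{d-i}(N,\partial N;\Lambda)\to H^{d-i}(M,\partial_0M;f^*\Lambda).$$
Say that $f$ **has framed duals** if $f^!$ maps $\ker w_2\subset\pi_2N=H_2(\tilde N)$ onto $H^{d-2}(M,\partial_0M;f^*\Lambda)$.

**Theorem B.** *If $q\le d-2$, then $\eta$ is an equivalence from $\operatorname{Emb}^{\rm ad}(M,N)$ to the space of all points of $T_\infty(M,N)$ whose underlying map $M\to N$ has framed duals.*

**Theorem C.** *Suppose that $q\le d-2$ and that $e$ is not negligible.*

1. *Tying a suitable local knot into $e$ gives an embedding that is not isotopic to $e$ but has the same image in $\pi_0T_\infty(M,N)$.*
2. *Let $N_2$ be $N$ with two interior points of $C$ removed. Then $\operatorname{Emb}(M,N_2)\to T_\infty(M,N_2)$ is not an equivalence between the components of $e$ and $\eta(e)$.*

Thus, when $q\le d-2$ and $\tilde N$ is spin, the tower for the twice-punctured target converges on the component of $e$ if and only if $\pi_1C\to\pi_1N$ is an isomorphism.

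**Corollary D.** *Let $e$ be admissible.*

1. *Fix $i\ge2$. For large $k$, the map $\pi_i(\operatorname{Emb}(M,N),e)\to\pi_iT_k(M,N)$ is injective. Its image is the image of $\pi_iT_l(M,N)$ for $l\gg k$.*
2. *If $C\to N$ is $(d-h-1)$-connected, with $1\le h\le d-3$, then $\eta_k$ is $(k(d-h-2)-h+1)$-connected between the components of $e$ and $\eta_k(e)$, whatever $q$ is.*

**Examples.**

- For any closed connected $M$ of dimension at least three, the tower converges on the component of $M\times\mathrm{pt}\subset M\times S^2$. Neither (GKW) nor (KK) applies.
- Let $N$ be closed, simply connected and spin, and let $M^{d-2}$ be closed, connected and oriented. Over the maps $f$ with $f_*[M]$ primitive, $T_\infty(M,N)$ is exactly the space of embeddings with simply connected complement.
- Let $M\subset S^d$ be the exterior of a knot with noncyclic group. Then $q\ge d-1$ and (KK) does not apply, yet $\eta_k$ is $k(d-3)$-connected on the component of the inclusion.

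I do not settle the case of negligible embeddings that are not admissible, nor dimensions three and four.

The proofs use (GKW) and (KK). The main new step is Proposition 2, which computes the complement of a point of $T_\infty(M,N)$. Tillmann and Weiss [TW] studied this construction for actual embeddings of codimension at least three. They also observed that polynomial homotopy functors of the complement are polynomial in the sense of manifold calculus. Complements of points of $T_k$, with values in Goodwillie approximations, appear in [Ji]. Auxiliary 2-handles are used in a related way in [GRW, §3].

## 2. Tools

Limits and fibres are homotopy limits and homotopy fibres. Corners are smoothed without comment. A map is $n$-connected if all its fibres are $(n-1)$-connected.

We use the model of [W, §10]. Let $\mathcal O(M)$ be the poset of open subsets of $M\setminus\partial_1M$ containing its boundary. Let $\mathcal O_k(M)$ consist of the disjoint unions of an open collar and at most $k$ open discs, and put $\mathcal O_\infty=\bigcup_k\mathcal O_k$. By isotopy invariance we need not distinguish a compact triad from the complement of its $\partial_1$.

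For an isotopy invariant cofunctor $F$ on $\mathcal O_\infty(M)$, with values in spaces or spectra, set
$$T_kF(V)=\lim_{U\in\mathcal O_k,\ U\subset V}F(U),\qquad k\le\infty .$$
For finite $k$ this cofunctor is isotopy invariant and has *degree $\le k$* [W, §§3–4]. This means that it gives a cartesian cube on $S\mapsto V\setminus\bigcup_{i\in S}A_i$ whenever $A_0,\dots,A_k\subset V$ are disjoint closed sets missing the boundary.

The following lemma is the handle induction from the proof of [GW, 2.3].

**Lemma 1.** *Let $M$ have handle dimension at most $q$, with $q\ge 0$. Let $\phi:F\to G$ be a map of isotopy invariant cofunctors of degree $\le k$ on $\mathcal O(M)$.*

*(a) If $\phi$ is $c$-connected on $\mathcal O_\infty$, it is $(c-qk)$-connected at $M$.*

*(b) If $\phi$ is an equivalence on $\mathcal O_k$, it is an equivalence at $M$.*

*(c) Let $X$ be isotopy invariant on $\mathcal O_\infty$. Suppose that the $k$-cubes $S\mapsto X(\mathrm{collar}\sqcup\bigsqcup_{s\in S}D_s)$ given by $k$ discs are $c$-cartesian. Then $T_kX(M)\to T_{k-1}X(M)$ is $(c-qk)$-connected.*

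*Proof.* (a) Choose $k+1$ parallel cocores in each $q$-handle, and let $A_i$ be the union of the $i$-th cocores. Removing a nonempty collection of the $A_i$ lowers the handle dimension. A limit over a punctured $(k+1)$-cube lowers connectivity by at most $k$. Now induct on $q$.

(b) Induction on the number of discs shows that $\phi$ is an equivalence on $\mathcal O_\infty$. Apply (a).

(c) On an element of $\mathcal O_\infty$, the map $T_kX\to T_{k-1}X$ is pulled back from the product of the comparison maps of these $k$-cubes [GW, proof of 2.3, Case 1]. So it is $c$-connected there. Apply (a). ∎

The spaces $T_\infty(M,N)$ admit restriction, postcomposition with embeddings, and extension by the identity, all compatibly with $\eta$ [KK1, §2.3]. We need two further properties.

**Isotopy extension** ([KnK, Theorem 6.1], [KK1, §2.3(f)]). Let $\dim M=d$, and let $R\subset M$ be a compact codimension zero subtriad of handle dimension at most $d-3$. For an embedding $r:R\to N$, put
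$$M_1=\overline{M\setminus R},\qquad N_1=\overline{N\setminus r(R)}.$$
Extension by $r$ identifies $T_\infty(M_1,N_1)$ with the fibre over $r$ of
$$T_\infty(M,N)\to T_\infty(R,N)\simeq\operatorname{Emb}(R,N).$$

**Thickening** [KK1, §2.4]. Let $\xi$ be a vector bundle on $M$ of rank $d-\dim M$, extending the normal bundle of $\partial_0M\subset\partial N$. Then
$$\operatorname{Emb}(D\xi,N)\to T_\infty(D\xi,N)\to\operatorname{Bun}(TD\xi,TN)$$
is pulled back from the corresponding sequence for $M$. Here $\operatorname{Bun}$ denotes bundle monomorphisms.

Every point of $T_\infty(M,N)$ lifts to $T_\infty(D\xi,N)$ when $\xi$ is its formal normal bundle. Thickening does not change the fibres of $\eta$, the homotopy type of the complement, or $f^!$, and it does not increase $q$. So it suffices to prove Theorems A, B and C for $\dim M=d$. We assume this in §§3–5 and §7.

## 3. Formal complements

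Put $N'=N\setminus\partial_0M\simeq N$. Let $x\in T_\infty(M,N)$ have components $x_U\in\operatorname{Emb}(U,N)$ and underlying map $f:M\to N$. For $U\in\mathcal O_\infty(M)$, let $C_x(U)$ be the fibre over $x_U$ of
$$\{(g,z)\in\operatorname{Emb}(U,N)\times N' : z\notin g(U)\}\to\operatorname{Emb}(U,N).$$
By ordinary isotopy extension, this has the homotopy type of $N$ minus finitely many points. Define the **formal complement**
$$C_x=\lim_{U\in\mathcal O_\infty(M)}C_x(U).$$
These spaces all map to $N$. A tilde denotes pullback along $p$, and $\operatorname{Fr}$ denotes pullback of the frame bundle of $N$. Each $\tilde C_x(U)$ is simply connected. For an embedding $e$ there is a natural map $C\to C_{\eta(e)}$.

We next describe the homology that $\tilde C_x$ ought to have. Let $N^+$ be $N$ with an open exterior collar attached. For $y\in N$, put
$$\mathcal P_y=\operatorname{cofib}\big(\Sigma^\infty_+(\tilde N^+\setminus p^{-1}y)\to\Sigma^\infty_+\tilde N^+\big).$$
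These wedges of $d$-spheres form a parametrised spectrum over $N$ with $H_d(\mathcal P)=\Lambda$.

A point $z\in\tilde N$ defines a point of $\Omega^\infty\mathcal P_y$, canonically null when $y\ne p(z)$. So for $V\in\mathcal O(M)$ and any map $g:V\to N$ relative to the boundary, we can form
$$E_g(V)=\operatorname{fib}\big(\Sigma^\infty_+\tilde N'\to\Gamma(V,\partial V;g^*\mathcal P)\big),$$
where $\Gamma$ is the spectrum of sections vanishing on $\partial V$. The same nullhomotopies give a map, natural in $(V,g)$,
$$\Sigma^\infty_+p^{-1}(N'\setminus gV)\to E_g(V).\tag{1}$$
For an embedding of a compact triad, (1) is an equivalence by Poincaré–Lefschetz duality. Hence $\Sigma^\infty_+\tilde C_x(U)\simeq E_f(U)$, naturally in $U$.

The cofunctor $E_f$ sends Mayer–Vietoris squares to cartesian squares. By Lemma 1(b), $E_f(M)\simeq\lim_UE_f(U)$. We obtain a natural map
$$\alpha:\Sigma^\infty_+\tilde C_x\to E_f(M).$$
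Since $M$ is a finite complex, $E_f(M)$ is bounded below, and there is a long exact sequence
$$\cdots\to H_iE_f(M)\to H_i(\tilde N)\xrightarrow{f^!}H^{d-i}(M,\partial_0M;f^*\Lambda)\to H_{i-1}E_f(M)\to\cdots.\tag{2}$$

Consider the following condition.

**(∗)** $H^j(M,\partial_0M;f^*\Lambda)=0$ for $j\ge d-1$, and $f^!$ maps $H_2(\tilde N)$ onto $H^{d-2}(M,\partial_0M;f^*\Lambda)$.

By (2), it says that $H_iE_f(M)\to H_i(\tilde N)$ is an isomorphism for $i\le1$.

**Proposition 2.** *(a) If (∗) holds and $C_x$ is nonempty, then $\tilde C_x$ is simply connected and $\alpha$ is an equivalence.*

*(b) If $e$ is negligible, then $C\to C_{\eta(e)}$ is an equivalence.*

*Proof.* We use the Goodwillie tower $P_r$ of the identity functor of pointed spaces [G2, G3, Jo]. It converges on simply connected spaces, and $P_1=\Omega^\infty\Sigma^\infty$. There are natural fibre sequences
$$P_rZ\to P_{r-1}Z\to\Omega^\infty\Sigma\,\mathbb D_r(\Sigma^\infty Z),\qquad \mathbb D_r(E)=(\partial_r\wedge E^{\wedge r})_{h\Sigma_r}.$$
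Here $\partial_r$ is nonequivariantly a wedge of spheres of dimension $1-r$, and $\mathbb D_r$ is $r$-excisive.

(a) Choose a point of $\tilde C_x$. It makes $U\mapsto\tilde C_x(U)$ a pointed diagram. Let $\bar E(V)$ be the cofibre of the resulting map $\mathbb S\to E_f(V)$, and write $\bar E=\bar E(M)$. Then $\bar E(U)\simeq\Sigma^\infty\tilde C_x(U)$. By (∗), $\bar E$ is 1-connected.

*Step 1: the layers commute with the limit.* The cofunctor $V\mapsto\bar E(V)$ sends the cubes defining "degree $\le k$" to strongly cartesian cubes of spectra. These are also strongly cocartesian. So $V\mapsto\mathbb D_r(\bar E(V))$ has degree $\le k$ for all $k\ge r$. Lemma 1(b), applied to the maps to its approximations $T_k$, gives
$$\mathbb D_r(\bar E)\simeq\lim_U\mathbb D_r(\bar E(U)).$$

*Step 2: simple connectivity.* Put $Y_r=\lim_UP_r\tilde C_x(U)$. Interchanging limits gives $\tilde C_x\simeq\lim_rY_r$. By Step 1, $Y_1=\Omega^\infty\bar E$, and there are fibre sequences
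$$Y_r\to Y_{r-1}\to\Omega^\infty\Sigma\,\mathbb D_r(\bar E).$$
The homotopy of $\mathbb D_r(\bar E)$ vanishes below degree $2r+(1-r)=r+1$. Thus $Y_r\to Y_{r-1}$ is $(r+1)$-connected. Since $Y_1$ is simply connected, so is $\tilde C_x$.

*Step 3: homology.* Let $\bar\alpha:\Sigma^\infty\tilde C_x\to\bar E$ be the reduced form of $\alpha$. Both spectra are 1-connected, so $\bar\alpha$ is 1-connected. The projections $\tilde C_x\to\tilde C_x(U)$ induce a map of towers $P_r\tilde C_x\to Y_r$. It is given by $\mathbb D_r(\bar\alpha)$ on layers. It is an equivalence on limits, since both limits are $\tilde C_x$ by Step 2.

Suppose that $\bar\alpha$ is $n$-connected. Then $\mathbb D_r(\bar\alpha)$ has connectivity at least
$$n+2(r-1)+(1-r)=n+r-1.$$
By induction on $r$, the map
$$\operatorname{fib}(P_r\tilde C_x\to P_1\tilde C_x)\to\operatorname{fib}(Y_r\to Y_1)$$
is $(n+1)$-connected. This persists for $r=\infty$, because each homotopy group stabilises in both towers. For $r=\infty$ the map of total spaces is an equivalence, and the bases are simply connected. So the map of bases, $\Omega^\infty\bar\alpha$, is $(n+2)$-connected. By induction on $n$, $\bar\alpha$ is an equivalence.

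(b) The composite $\Sigma^\infty_+\tilde C\to\Sigma^\infty_+\tilde C_{\eta(e)}\to E_e(M)$ is the equivalence (1). Since $\tilde C$ is simply connected, (∗) holds. By (a), $\tilde C\to\tilde C_{\eta(e)}$ is a homology equivalence of simply connected spaces. ∎

## 4. Embedding handles in a formal complement

Let $J$ be a compact $d$-dimensional triad of handle dimension at most two, with $\partial_0J\subset\partial N$ disjoint from $\partial_0M$.

**Proposition 3.** *Let $\mathcal X_x$ be the fibre over $x$ of $T_\infty(M\sqcup J,N)\to T_\infty(M,N)$.*

*(a) If $e$ is negligible, then $\operatorname{Emb}(J,C)\to\mathcal X_{\eta(e)}$ is an equivalence.*

*(b) Suppose that $q\le d-2$ and that the underlying map $f$ of $x$ has framed duals. Suppose that $J$ is a nonempty disjoint union of 2-handles and that $\operatorname{Bun}(TJ,TN)\ne\emptyset$. Then $\mathcal X_x\ne\emptyset$.*

*Proof.* For $V\in\mathcal O_\infty(J)$ put
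$$X(V)=\lim_{U\in\mathcal O_\infty(M)}\operatorname{fib}_{x_U}\big(\operatorname{Emb}(U\sqcup V,N)\to\operatorname{Emb}(U,N)\big).$$
Since $\mathcal O_\infty(M\sqcup J)=\mathcal O_\infty(M)\times\mathcal O_\infty(J)$, we have $\mathcal X_x=T_\infty X(J)$. If $V$ is a collar, $X(V)$ is contractible.

A point $y\in X(V)$ determines a point $(x,y)\in T_\infty(M\sqcup V,N)$. An embedded disc is equivalent to a framed point. So, for a further disc $D$, interchanging limits and fibres gives
$$\operatorname{fib}_y\big(X(V\sqcup D)\to X(V)\big)\simeq\operatorname{Fr}(C_{(x,y)}).\tag{3}$$

(a) Take $x=\eta(e)$. We show by induction on the number of discs that $\operatorname{Emb}(V,C)\to X(V)$ is an equivalence. On adding a disc, (3) identifies the map of fibres over $g\in\operatorname{Emb}(V,C)$ with
$$\operatorname{Fr}(C\setminus gV)\to\operatorname{Fr}(C_{\eta(e\sqcup g)}).$$
The embedding $e\sqcup g$ is negligible, so this is an equivalence by Proposition 2(b). Hence $\mathcal X_x\simeq T_\infty(J,C)$. This is $\operatorname{Emb}(J,C)$ by (GKW), since $2\le d-3$.

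(b) Condition (∗) holds for $x$. It also holds for every $(x,y)$, because adding a collar and discs changes the relative cohomology only in degree zero. All the formal complements are nonempty: use a point of $\partial N\setminus(\partial_0M\cup\partial_0J)$. So Proposition 2(a) applies to all of them.

*The first stage is nonempty.* Trivialise $TJ$. Taking derivatives gives a map $X(V)\to\operatorname{Map}_\partial(V,\operatorname{Fr}C_x)$, which is an equivalence on $\mathcal O_1(J)$. By Lemma 1(b),
$$T_1X(J)\simeq\operatorname{Map}_{\partial_0J}(J,\operatorname{Fr}C_x).$$
We must show that the framed attaching circles are nullhomotopic in $\operatorname{Fr}C_x$. They are nullhomotopic in $\operatorname{Fr}N$ by hypothesis.

By Proposition 2(a) and (2), we have $\pi_1C_x\cong\pi$, and the image of $\pi_2C_x\to\pi_2N$ is $\ker f^!$. Having framed duals gives $\ker f^!+\ker w_2=\pi_2N$. Hence $w_2(\pi_2C_x)=w_2(\pi_2N)$. Compare the exact sequence
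$$\pi_2C_x\xrightarrow{w_2}\pi_1O(d)\to\pi_1\operatorname{Fr}C_x\to\pi_1C_x$$
with the one for $N$. It follows that $\pi_1\operatorname{Fr}C_x\to\pi_1\operatorname{Fr}N$ is injective. So $T_1X(J)\ne\emptyset$.

*The higher stages lift.* Fix $k\ge2$ and $k$ disjoint discs in $J$. Let $V_S$ be the union of a collar and the discs indexed by $S$. Fix $y\in X(V_{\{1,\dots,k-1\}})$, and consider the $(k-1)$-cube
$$S\mapsto\tilde C_{(x,y|V_S)},\qquad S\subset\{1,\dots,k-1\}.$$
By Proposition 2(a), its vertices are simply connected. Its suspension spectrum is the cube of fibres of the maps from one fixed spectrum to $\prod_{s\in S}\mathcal P_{y(s)}$, where $y(s)$ is the centre of the $s$-th disc. So its square faces are homology pushouts, and its edges have relative homology concentrated in degree $d$.

By the Whitehead and Hurewicz theorems, the cube is strongly cocartesian with $(d-1)$-connected edges. By the higher Blakers–Massey theorem [G2, 2.3], it is $c_k$-cartesian, where $c_k=1+(k-1)(d-2)$.

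The cube $S\mapsto\operatorname{Fr}C_{(x,y|V_S)}$ is also $c_k$-cartesian, since both cubes are base changes of the same cube over the connected space $N$. This holds for every $y$. So (3) and [G2, 1.18] show that the $k$-cube $S\mapsto X(V_S)$ is $c_k$-cartesian.

By Lemma 1(c), $T_kX(J)\to T_{k-1}X(J)$ has connectivity at least
$$c_k-2k\ \ge\ 1+3(k-1)-2k\ =\ k-2\ \ge\ 0.$$
Every map in the tower is therefore surjective on components. Since $T_1X(J)$ is nonempty, so is the limit. ∎

## 5. Proofs of Theorems A and B

An **enlargement** of $M$ is a triad $M'=M\cup_AJ$ together with a subtriad $R\subset M$, such that:

- $A=\partial_0J$ lies in the interior of $\partial_1M$, and $J$ has handle dimension at most two;
- $R$ is a neighbourhood of $\partial_0M\cup A$ in $M$, of handle dimension at most $d-3$.

Removing $R$ turns $M$ into $M_1$ and $M'$ into $M_1\sqcup J$. By isotopy extension, each $x\in T_\infty(M,N)$ comes, up to homotopy, from some $x_1\in T_\infty(M_1,N_1)$. The fibre of $T_\infty(M',N)\to T_\infty(M,N)$ over $x$ is then $\mathcal X_{x_1}$.

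The inclusion $N_1\to N$ is 2-connected, so a negligible embedding of $M$ restricts to a negligible embedding $M_1\to N_1$. By Proposition 3(a), the following square is cartesian:
$$\begin{array}{ccc}
\operatorname{Emb}^{\rm neg}(M',N)&\longrightarrow&T_\infty(M',N)\\
\downarrow&&\downarrow\\
\operatorname{Emb}^{\rm neg}(M,N)&\longrightarrow&T_\infty(M,N).
\end{array}\tag{4}$$
In both rows, "neg" means that the restriction to $M$ is negligible.

### Proof of Theorem A

Let $e$ be admissible. Identify $M$ with $e(M)$, and let $\bar C$ be the closure of $C$. We construct an enlargement $M'\subset N$ satisfying the hypothesis of (KK).

Consider connected finite complexes $L$, obtained from $\partial_1M$ by attaching 1- and 2-cells, with a map to $\bar C$ extending the inclusion. Fix one such complex $L_0$. For every $L\supset L_0$, and also for $L=\bar C$, van Kampen's theorem gives
$$\pi_1(M\cup_{\partial_1M}L)=\langle\,\pi_1L,\ y_1,\dots,y_s\mid\rho_1,\dots,\rho_t\,\rangle.$$
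Here the $\rho_j$ are fixed words in the $y_i$ and elements of $\pi_1L_0$.

Since $\pi_1\bar C\to\pi_1N$ is an isomorphism, there are $c_i\in\pi_1\bar C$ with two properties. The equations $y_i=c_i$ follow from this presentation, and $\rho_j(c_1,\dots,c_s)=1$ holds in $\pi_1\bar C$. These statements involve only finitely many elements and relations of $\pi_1\bar C$. They therefore hold for some finite $L$. For this $L$, the map $\pi_1L\to\pi_1(M\cup L)$ is an isomorphism.

If $w_2(\pi_2N)\ne0$, also wedge onto $L$ a 2-sphere in $\bar C$ on which $w_2$ is nonzero. One exists because $e$ is admissible.

Since $d\ge5$, general position lets us realise the cells of $L$ as handles in $\bar C$, attached to a collar on $\partial_1M$. Their attaching regions meet $\partial_1M$ inside a regular neighbourhood $A$ of a finite graph. Let $J$ be $A\times[0,1]$ together with the handles. Let $R$ be the disjoint union of a collar on $\partial_0M$ and a slightly larger regular neighbourhood of the graph in $M$. This gives an enlargement $M'\simeq M\cup L$, with an embedding $e':M'\to N$ extending $e$.

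The duals of the new handles have index at least $d-2\ge3$. So $\partial_1M'$ maps 2-connectedly to the union of the collar and the new handles, which is equivalent to $L$. Therefore $\partial_1M'\to M'$ is an equivalence on fundamental groupoids. Moreover, either $w_2$ vanishes on $\pi_2N$, and hence on $\pi_2M'$, or it is nonzero on $\pi_2\partial_1M'$. So (KK) applies to $M'$.

It follows that the top map in (4) has contractible fibre over $\eta(e')$. Hence the bottom map has contractible fibre over $\eta(e)$. The fibre of $\operatorname{Emb}^{\rm ad}(M,N)\to T_\infty(M,N)$ over $\eta(e)$ is a nonempty union of components of that fibre, so it is contractible too. This holds for every admissible $e$, which proves the theorem. ∎

### Proof of Theorem B

For a negligible $e$, (1) and (2) show that $e^!$ maps $H_2(\tilde N)$ onto $H^{d-2}(M,\partial_0M;e^*\Lambda)$, with kernel the image of $\pi_2C$. So a negligible embedding is admissible if and only if it has framed duals.

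By Theorem A, it remains to prove the following: every $x$ whose underlying map $f$ has framed duals is homotopic to $\eta(e)$ for some negligible $e$.

Write $M=R\cup\bigsqcup_aQ_a$, where $R$ has handle dimension at most $d-3$ and the $Q_a$ are $(d-2)$-handles. If there are no $Q_a$, use (GKW). Otherwise choose disjoint 2-discs $\delta_a\subset\partial_1R$, where $\delta_a$ is a normal disc to the attaching sphere of $Q_a$, extending slightly beyond the attaching region. Attach a 2-handle $J_a$ along $\partial\delta_a$ with the trivial framing determined by $\delta_a$. This defines an enlargement $M'=M\cup\bigsqcup_a J_a$.

*(KK) applies to $M'$.* Turn the handle decomposition upside down. Then $M'$ is built from $\partial_1M'$ by attaching 2-handles along the belt circles of the $Q_a$, and handles of index at least three. The belt circle of $Q_a$ is parallel to $\partial\delta_a$, so it bounds a parallel copy of the core of $J_a$ in $\partial_1M'$.

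Up to homotopy, $M'$ is thus obtained from $\partial_1M'$ by wedging on the spheres $\delta_a\cup\operatorname{core}(J_a)$ and attaching cells of dimension at least three. By the choice of framing, $w_2$ vanishes on these spheres. This verifies the hypothesis of (KK).

*The point $x$ lifts to $T_\infty(M',N)$.* We check the hypotheses of Proposition 3(b) for $x_1$. Each $J_a$ embeds in a collar of $\partial N_1$ near $\delta_a$, which provides the bundle map.

The underlying map $f_1$ of $x_1$ fits into a diagram with exact rows and coefficients in $\Lambda$:
$$\begin{array}{ccccccc}
H_3(\tilde N,\tilde N_1)&\to&H_2(\tilde N_1)&\to&H_2(\tilde N)&\to&0\\
\downarrow{\scriptstyle\cong}&&\downarrow{\scriptstyle f_1^!}&&\downarrow{\scriptstyle f^!}\\
H^{d-3}(R,\partial_0M)&\to&H^{d-2}(M,R)&\to&H^{d-2}(M,\partial_0M)&\to&0 .
\end{array}$$
The left vertical map is duality for the embedding of $R$. Since $w_2$ on $H_2(\tilde N_1)$ factors through $H_2(\tilde N)$, a diagram chase shows that $f_1$ has framed duals. So Proposition 3(b) provides the lift.

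By (KK), the lift comes from an embedding of $M'$. Let $e$ be its restriction to $M$, so that $\eta(e)\simeq x$. The manifold $N$ is obtained from $\bar C$ by attaching handles of index at least two. The 2-handles are attached along the belt circles of the $Q_a$, and these circles bound discs in $\bar C$, supplied by the $J_a$. Hence $e$ is negligible. ∎

## 6. Finite stages

The next lemma holds for $M$ of any dimension. For its case $h=-\infty$, compare [GRW, §2].

**Lemma 4.** *Let $e:M\to N$ be an embedding. Suppose that $H^j(M,\partial_0M;e^*\mathcal A)=0$ for all $j>h$ and all $\mathbb Z\pi$-modules $\mathcal A$, where $h\ge1$ or $h=-\infty$. Then, for $l\ge2$, the fibre of $T_l(M,N)\to T_{l-1}(M,N)$ over $e$ is $((l-1)(d-2)-lh)$-connected.*

*Proof.* Let $\nabla_l\subset M^l$ consist of the tuples with two equal entries or an entry in $\partial_0M$. By [W, §§9–10], the fibre in question is the space of sections, prescribed near $\nabla_l$, of a fibration over $(M^l\setminus\nabla_l)/\Sigma_l$.

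The fibres of that fibration are total fibres of $l$-cubes of configuration spaces of $N$. They are $(l-1)(d-2)$-connected by the higher Blakers–Massey theorem. The fibration is pulled back from the unordered configuration space of $N$, whose fundamental group is $\pi\wr\Sigma_l$. By obstruction theory, it suffices to show that
$$H^j_{\Sigma_l}(M^l,\nabla_l;\mathcal A)=0$$
for $j>lh$ and all $\pi\wr\Sigma_l$-modules $\mathcal A$.

First ignore $\Sigma_l$. The chain complex of $(M,\partial_0M)$ over $\mathbb Z\pi$ is equivalent to a projective complex in degrees at most $h$. So the product pair $(M,\partial_0M)^l$ has no cohomology above degree $lh$, for any $\pi^l$-module. Filter it by the number of distinct entries. By induction on $l$, the diagonal strata contribute only in degrees at most $(l-1)h$. Since $(l-1)h+1\le lh$, the nonequivariant claim follows.

The group $\Sigma_l$ acts freely off $\nabla_l$, so the equivariant cohomology vanishes above $\dim M^l$. In the highest degree where it is nonzero for some module, it is right exact in $\mathcal A$. Every module is a quotient of one induced from the finite index subgroup $\pi^l$. By Shapiro's lemma, that degree is at most $lh$. ∎

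### Proof of Corollary D

(2) By duality, the hypothesis of Lemma 4 holds. The layers above stage $k$ are $(k(d-h-2)-h)$-connected, and their connectivities tend to infinity. This gives the estimate for $T_\infty\to T_k$ on the relevant components. Now apply Theorem A.

(1) The homotopy groups of $\operatorname{Emb}(M,N)$ are countable. So are those of $T_k(M,N)$, since the proof of Lemma 1 expresses it as an iterated finite limit of framed configuration spaces. By Theorem A and the Milnor sequence, $\lim^1_k\pi_iT_k$ is countable for every $i\ge2$.

A tower of countable abelian groups with countable $\lim^1$ is Mittag-Leffler [Gr]. So $\pi_i(\operatorname{Emb}(M,N),e)$ is the limit of the tower of stable images, whose maps are surjective. This limit is countable, so that tower is eventually constant. ∎

## 7. Proof of Theorem C

Since $q\le d-2$, the complement $C$ is connected and $\pi_1C\to\pi$ is onto. Its kernel is normally generated by the belt circles of the $(d-2)$-handles. As $e$ is not negligible, some belt circle $\mu$ is nontrivial in $\pi_1C$.

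### Part 2

Suppose that $\eta$ for $(M,N_2)$ is an equivalence between the components of $e$ and $\eta(e)$.

Choose small discs $D_1,D_2$ around the two points, and a larger disc $D\subset C$ containing both. Let $e_1$ and $e_2$ be the resulting embeddings of $M\sqcup D_1$ and $M\sqcup D_1\sqcup D_2$ in $N$. Let $\Phi_j$ be the fibre of $\eta$ over $\eta(e_j)$, based at $e_j$.

By isotopy extension, $\pi_i\Phi_2=0$ for $i\ge1$. The inclusions $D_1\subset D_1\sqcup D_2\subset D$ make $\Phi_1$ a retract of $\Phi_2$, so also $\pi_i\Phi_1=0$ for $i\ge1$.

Put $C'=C\setminus D_1\simeq C\vee S^{d-1}$. As in (3), the fibre of $\Phi_2\to\Phi_1$ is the fibre of $C'\to C_{\eta(e_1)}$. Hence
$$\pi_{d-1}\tilde C_{\eta(e_1)}\cong\pi_{d-1}C'\cong\pi_{d-1}C\oplus\mathbb Z[\pi_1C],\tag{5}$$
compatibly with the action of $\mu$, which lifts to a loop in $\tilde C'$.

Let $\phi$ be the self-map of $S^1\vee S^{d-1}$ that is the identity on $S^1$ and represents $2-t\in\mathbb Z[t^{\pm1}]$ on $S^{d-1}$. For simply connected pointed $Z$, it induces a self-equivalence of $\operatorname{Map}_*(S^1\vee S^{d-1},Z)$. Indeed, the induced map lies over the connected space $\Omega Z$, and it is homotopic to the identity on the fibre over the constant loop.

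This property passes to limits, so it holds for $Z=\tilde C_{\eta(e_1)}$. Thus $2-\mu$ acts bijectively on (5), and hence on its summand $\mathbb Z[\langle\mu\rangle]$. But the cokernel there is $\mathbb Z[1/2]$ if $\mu$ has infinite order, and $\mathbb Z/(2^n-1)$ if $\mu$ has order $n\ge2$. This is a contradiction. ∎

### Part 1

The following construction uses two embeddings of a contractible manifold, as in [GRW, Example 4.3].

**Lemma 5.** *For each prime $\ell$ there is a framed long knot $K:D^{d-2}\times D^2\to D^d$ with the following properties.*

- *It has the same image in $\pi_0T_\infty$ as the trivial knot.*
- *If $G$ is its group and $\mu$ a meridian, then $G/\langle\!\langle\mu^\ell\rangle\!\rangle$ is not cyclic.*

*Proof.* Choose $a,b\ge2$ with $a,b,\ell$ pairwise coprime. By Zeeman [Z], the $\ell$-twist spin of the $(a,b)$ torus knot is a fibred knot in $S^4$. Its fibre is the punctured Brieskorn homology sphere $\Sigma(a,b,\ell)$, and its monodromy has order $\ell$.

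Let $Y$ be a two-dimensional spine of the fibre. It is acyclic and not simply connected. The knot group is $G=\pi_1Y\rtimes\langle\mu\rangle$, with $\mu^\ell$ central. So $G/\langle\!\langle\mu^\ell\rangle\!\rangle=\pi_1Y\rtimes\mathbb Z/\ell$ is not cyclic.

Spin $d-4$ times to obtain a knot in $S^d$. Spinning preserves the group and the meridian. It smashes the infinite cyclic cover of the exterior with $S^1_+$, so that cover remains acyclic. Remove a small ball $B'$ centred on the knot to obtain a long knot $K$ in the complementary ball $B$.

By general position, embed $Y$ in the interior of $B\setminus K$, inducing the inclusion $\pi_1Y\subset G$. Let $\nu$ be a regular neighbourhood of $Y$. Then $\Delta=S^d\setminus\operatorname{int}\nu$ is contractible, by general position and Alexander duality. Its double is $S^d$ by the h-cobordism theorem. So there is an embedding $j:\Delta\to S^d$ whose closed complement is another copy of $\Delta$. By the disc theorem we may take $j$ to be the identity on $B'$.

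The exterior of $jK$ is obtained from that of $K$ by replacing $\nu$ with $\Delta$. Its group is $G/\pi_1Y=\mathbb Z$. Its infinite cyclic cover is still acyclic, since acyclic pieces have been replaced by acyclic pieces. So the exterior is homotopy equivalent to $S^1$. By Levine's unknotting theorem ([L], and [S] for $d=5$), the image of $jK$ is unknotted. After reparametrising $K$, we may assume that $jK$ is isotopic to the trivial long knot. Framings cause no difficulty, since $\pi_{d-2}SO(2)=0$.

Let $W=B\setminus\operatorname{int}\nu$, with $\partial_0W=\partial B$. The inclusion $\partial_0W\to W$ is a homotopy equivalence. So $T_1(W,B)$ is contractible, and by Lemma 4 so is $T_\infty(W,B)$. The inclusion of $W$ and $j|_W$ therefore have the same image in $\pi_0T_\infty(W,B)$. Restricting along $K$ proves the lemma. ∎

Choose a prime $\ell$ dividing the order of $\mu\in\pi_1C$, or any prime if the order is infinite. Choose a ball in $N$ meeting $e(M)$ in a standard piece $D^{d-2}\times D^2$ of the handle with belt circle $\mu$. Replace this piece by $K$, and call the result $e_K$. By Lemma 5 and extension by the identity, $\eta(e_K)\simeq\eta(e)$.

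Suppose that $e_K$ is isotopic to $e$. The isotopy and the ball lie in a compact connected codimension zero submanifold $N_0\subset N$. The group $\Pi=\pi_1(N_0\setminus eM)$ is finitely presented. The order $n$ of $\mu$ in $\Pi$ is infinite or divisible by $\ell$.

Put $G_n=G/\langle\!\langle\mu^n\rangle\!\rangle$, with $G_\infty=G$. This group is not cyclic, and $\mu$ has order $n$ in it. By van Kampen's theorem,
$$\pi_1(N_0\setminus e_KM)=\Pi*_{\langle\mu\rangle}G_n .$$
The isotopy gives an isomorphism from this group to $\Pi$ carrying $\langle\mu\rangle$ to a conjugate of itself. The same is true for an isotopy of the source before thickening, since orthogonal automorphisms of the normal bundle preserve the belt circle.

Iterating, we obtain
$$\Pi\cong\Pi*_{\langle\mu\rangle}G_n*_{\langle\mu\rangle}\cdots*_{\langle\mu\rangle}G_n$$
with arbitrarily many factors. Each edge group is cyclic and is a proper subgroup of both adjacent vertex groups. But Bestvina and Feighn [BF] bound the number of vertices in reduced splittings of a finitely presented group over small subgroups, in particular over cyclic ones. This contradiction shows that $e_K$ is not isotopic to $e$. ∎

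## References

- [BF] M. Bestvina, M. Feighn, *Bounding the complexity of simplicial group actions on trees*, Invent. Math. 103 (1991).
- [G2] T. Goodwillie, *Calculus II: Analytic functors*, K-Theory 5 (1992).
- [G3] T. Goodwillie, *Calculus III: Taylor series*, Geom. Topol. 7 (2003).
- [GK] T. Goodwillie, J. Klein, *Multiple disjunction for spaces of smooth embeddings*, J. Topol. 8 (2015).
- [Gr] B. Gray, *Spaces of the same n-type, for all n*, Topology 5 (1966).
- [GRW] S. Galatius, O. Randal-Williams, *The Alexander trick for homology spheres*, arXiv:2308.15607.
- [GW] T. Goodwillie, M. Weiss, *Embeddings from the point of view of immersion theory: Part II*, Geom. Topol. 3 (1999).
- [Ji] H. Jin, *Embedding calculus, Goodwillie calculus and link invariants*, arXiv:2511.04582.
- [Jo] B. Johnson, *The derivatives of homotopy theory*, Trans. Amer. Math. Soc. 347 (1995).
- [KK1] M. Krannich, A. Kupers, *Embedding calculus for surfaces*, Algebr. Geom. Topol. 24 (2024).
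- [KK2] M. Krannich, A. Kupers, *The Disc-structure space*, arXiv:2205.01755.
- [KK3] M. Krannich, A. Kupers, *Infinity-operadic foundations for embedding calculus*, arXiv:2409.10991.
- [KnK] B. Knudsen, A. Kupers, *Embedding calculus and smooth structures*, Geom. Topol. 28 (2024).
- [L] J. Levine, *Unknotting spheres in codimension two*, Topology 4 (1965).
- [S] J. Shaneson, *Embeddings with codimension two of spheres in spheres and h-cobordisms of $S^1\times S^3$*, Bull. Amer. Math. Soc. 74 (1968).
- [TW] S. Tillmann, M. Weiss, *Occupants in manifolds*, arXiv:1503.00498.
- [W] M. Weiss, *Embeddings from the point of view of immersion theory: Part I*, Geom. Topol. 3 (1999); erratum, Geom. Topol. 15 (2011).
- [Z] E. C. Zeeman, *Twisting spun knots*, Trans. Amer. Math. Soc. 115 (1965).
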